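\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{propAone}{Proposition A.1}
\newtheorem*{lemAtwo}{Lemma A.2}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Inverse-square chains]{Concentration, analyticity and transfer operators for inverse-square chains with arbitrary spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider spin chains with bounded vector spins and inverse-square pair couplings of arbitrary sign. We prove that uniqueness of the Gibbs measure by itself implies Gaussian concentration, decay of correlations at the rate of the interaction, and analyticity of the pressure. If the magnetisation vanishes, it also implies the Ruelle--Perron--Frobenius theorem. We deduce that the inverse-square $O(n)$ chain has no phase transition for any $n\ge2$. For the ferromagnet, the logarithm of the susceptibility is of order $\beta$, in agreement with the renormalisation group analysis of Kosterlitz.
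\end{abstract}

\maketitle

\section{Introduction}

Spin chains with couplings of order $k^{-\alpha}$ change character at $\alpha=2$. For $\alpha>2$ the Gibbs measure is unique and the pressure is analytic at all temperatures \cite{Ruelle,CO}. For $1<\alpha\le2$ the Ising ferromagnet, known as the Dyson model, has a phase transition \cite{Dyson,FS}. This paper treats the borderline $\alpha=2$ for general spins and couplings.

Let $\B$ be the closed unit ball of $\R^n$, let $\rho$ be a probability measure on $\B$ with support $E$, and put $X:=E^\Z$ and $\sigma_x(\omega):=\omega_x$. An \emph{inverse-square interaction} $\Phi$ is given by
\begin{equation}\label{eq:int}
\Phi_{\{x,y\}}(\omega):=-\omega_x\cdot J_{xy}\omega_y,\qquad J_{xy}=J_{yx}^{T}:=J(y-x)\ \ (x<y),\qquad \|J(k)\|\le k^{-2},
\end{equation}
where the $J(k)$ are real $n\times n$ matrices. Taking $E$ to be a set of basis vectors gives, up to a constant factor, every translation-invariant pair interaction of order $k^{-2}$ on a finite alphabet. An external field can be included in $\rho$. The \emph{$O(n)$ chain} is the case in which $\rho$ is uniform on the unit sphere and the $J(k)$ are scalars.

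For $\beta>0$, a finite set $\Lambda\subset\Z$ and $\tau\in\B^\Z$, let
\[
\gamma_\Lambda(d\omega\mid\tau):=\frac1{Z_\Lambda(\tau)}\exp\Big(-\beta\sum_{\{x,y\}\cap\Lambda\ne\emptyset}\Phi_{\{x,y\}}(\omega)\Big)\rho^{\otimes\Lambda}(d\omega_\Lambda),\qquad \omega=\tau\text{ off }\Lambda .
\]
Boundary spins are allowed to range over all of $\B$, and $\tau=0$ is the free boundary condition. A \emph{Gibbs measure} is a probability measure $\mu$ on $X$ with $\mu\gamma_\Lambda=\mu$ for all $\Lambda$. The \emph{pressure} is $\mathsf P(\beta):=\lim_N N^{-1}\log Z_{[0,N)}(0)$. We measure the spread of the magnetisation by
\[
\Delta(\beta):=\sup\{|\mu(\sigma_0)-\mu'(\sigma_0)|:\ \mu,\mu'\text{ Gibbs measures for }\beta\Phi\}.
\]

Gibbs measures on $X_+:=E^{\Z_+}$ are defined in the same way, with all spins at negative sites set to $0$. The half-line is governed by the potential $\phi(\eta):=\sum_{k\ge1}\eta_0\cdot J(k)\eta_k$ and its \emph{transfer operator}
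\[
\La f(\eta):=\int_E e^{\beta\phi(a\eta)}f(a\eta)\,\rho(da),\qquad f\in C(X_+).
\]
Let $\delta_xF$ be the largest change of a function $F$ caused by changing the spin at $x$. A measure $\mu$ satisfies the \emph{Gaussian concentration bound} (GCB) if there is $D<\infty$ such that, for all continuous $F$,
\begin{equation}\label{eq:gcb}
\mu\big(e^{F-\mu(F)}\big)\le e^{D\|\delta F\|_2^2},\qquad \|\delta F\|_2^2:=\sum_x(\delta_xF)^2 .
\end{equation}
For Ising ferromagnets these objects are understood up to the critical point.

\begin{thm}[\cite{EFMV,JOP,M1}]\label{thm:known}
Let $\rho$ be uniform on $\{\pm1\}$, let $J(k)=k^{-\alpha}$ with $1<\alpha\le2$, and let $\beta$ be smaller than the critical value. Then
\begin{itemize}
\item[(i)] the Gibbs measures on $\Z$ and on $\Z_+$ satisfy the GCB;
\item[(ii)] if $\alpha>\frac32$, then $\La$ has a positive continuous eigenfunction.
\end{itemize}
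\end{thm}

Makhmudov's proof of (i) in \cite{M1} rests on the log-Sobolev inequality of \cite{BD}, and hence on correlation inequalities for the Ising model. For other spins, or couplings of both signs, the GCB has been derived from Dobrushin's condition \cite{Kulske}, from summable variations \cite{CGT1}, or from a finitary coding \cite{CGT2}. Here the variations of $\phi$ are of order $1/k$, and Dobrushin's condition requires high temperature. Our first aim is to cover the whole uniqueness region of every interaction \eqref{eq:int}.

Our second aim is to find that region for the $O(n)$ chain. Like the planar $O(n)$ models, this chain is marginal for the Mermin--Wagner argument. There is no magnetisation \cite{Pfister}, but complex rotations \cite{MS,MMR} bound correlations only by a power that tends to $0$ with the temperature. This leaves room for a massless phase. The renormalisation group flow of Kosterlitz \cite{Kos} predicts that there is none for any $n\ge2$, and that the correlation length grows exponentially in $\beta$.

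For ferromagnets with $n\le4$ one can use Simon-type inequalities \cite{AS}. With them Spohn and Zwerger \cite{SZ} proved decay at the rate of the coupling above the critical temperature, and inserting a power-law bound into such an inequality is also a route to finite susceptibility. We know of no earlier proof, at low temperature, of finite susceptibility for $n\ge5$ or of uniqueness for $n\ge3$. Nor do we know one, for any $n\ge2$, of analyticity, concentration, or the predicted order of growth.

\begin{thmA}
Let $\Phi$ be an inverse-square interaction and let $\beta>0$.
\begin{itemize}
\item[(i)] Suppose that $\Delta(\beta)<1/(4000\beta)$, as is the case if the Gibbs measure is unique. Then there is a unique Gibbs measure $\mu$ on $\Z$ and a unique Gibbs measure $\nu$ on $\Z_+$. Both satisfy the GCB. There is $C<\infty$ such that under both, for all continuous $F$ and $G$,
\begin{equation}\label{eq:cov}
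|\Cov(F,G)|\le C\sum_{x,y}\frac{\delta_xF\,\delta_yG}{(1+|x-y|)^2}.
\end{equation}
\item[(ii)] Under the same hypothesis, $\mathsf P$ is analytic in a neighbourhood of $\beta$.
\item[(iii)] Suppose that every Gibbs measure has zero magnetisation. Then $\La$ has a positive continuous eigenfunction $h$ for its spectral radius $\lambda$. The measure $\nu$ is the only eigenprobability of $\La^*$. If $h$ is normalised by $\nu(h)=1$, then $\lambda^{-N}\La^Nf\to\nu(f)h$ uniformly for every $f\in C(X_+)$.
\item[(iv)] For the $O(n)$ chain with $n\ge2$, the conclusions of {\rm(i)--(iii)} hold at every $\beta>0$. The susceptibility $\chi(\beta):=\sum_{k\in\Z}|\mu(\sigma_0\cdot\sigma_k)|$ is at most $e^{C_n\beta}$ for $\beta\ge1$, where $C_n$ depends only on $n$. If $J(k)=k^{-2}$, then also $\chi(\beta)\ge\pi^{-1}e^{3\beta/n}$, and $k^2\mu(\sigma_0\cdot\sigma_k)$, $k\ge1$, is bounded away from $0$ and $\infty$.
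\end{itemize}
\end{thmA}

\begin{remark}
\begin{itemize}
\item[(1)] The exponent $2$ cannot be lowered. For $1<\alpha<2$ the critical Ising chain has a unique Gibbs measure \cite{ADS} and infinite susceptibility \cite{DCT}, so the GCB fails. In the same range the $O(n)$ chain orders at low temperature \cite{FILS}.
\item[(2)] By (i) and (ii), $\Delta(\beta)\ge1/(4000\beta)$ at every singularity of the pressure, and $\Delta(\beta)$ never takes a smaller positive value. This is a form of the Thouless effect \cite{Thouless} for arbitrary spins and signs. For Ising and Potts ferromagnets a much better lower bound on the jump is known \cite{ACCN}, and in the Ising case it is attained \cite{Bh}.
\item[(3)] Some hypothesis beyond uniqueness is to be expected in (iii), since an external field makes the eigenfunction less regular \cite{M2}.
\item[(4)] We do not determine the limit of $\beta^{-1}\log\chi(\beta)$, and we do not prove a log-Sobolev inequality.
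\end{itemize}
\end{remark}

The mechanism is that a long bond acts on a block of spins through its magnetisation, and so is screened when that magnetisation is small. Aizenman and Newman \cite{AN} used this for percolation; see also \cite{ACCN,DGT}. We implement it without correlation inequalities.

In Section \ref{sec:inter} we pass from one boundary condition to another through intermediate measures, one length scale at a time. The renewal structure is reminiscent of Berbee's argument \cite{Berbee}. The outcome is a polynomial bound on the influence of the boundary. In Section \ref{sec:conc} we upgrade it to \eqref{eq:gcb} and \eqref{eq:cov}, using block dynamics as in \cite{DS,AH} and an exchangeability argument as in \cite{Chatterjee}. Section \ref{sec:proof} proves Theorem A. The Appendix contains a Mermin--Wagner estimate in the entropy form of \cite{Pfister,FP}, and a cluster expansion.

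\section{Intermediate measures and the influence of the boundary}\label{sec:inter}

\subsection{Covariances}
Intervals are finite intervals of $\Z$. We write $I_r:=\{x\in\Z:|x|<r\}$, and $\Cov_\Lambda^\tau$ for the covariance under $\gamma_\Lambda(\cdot\mid\tau)$. We often use $\sum_{k\ge d}k^{-2}\le2/d$.

Suppose that $\tau$ and $\tau'$ differ outside $\Lambda$ only on a set $Y\subset\Lambda^c$. Then the law of the spins in $\Lambda$ under $\gamma_\Lambda(\cdot\mid\tau')$ is obtained from that under $\gamma_\Lambda(\cdot\mid\tau)$ by tilting with $e^W$, where
\begin{equation}\label{eq:field}
W:=\sum_{z\in\Lambda}b_z\cdot\sigma_z,\qquad b_z:=\beta\sum_{y\in Y}J_{zy}(\tau'_y-\tau_y),\qquad |b_z|\le2\beta\sum_{y\in Y}|y-z|^{-2}.
\end{equation}
For a bounded function $F$ of the spins in $\Lambda$ it follows that
\begin{equation}\label{eq:interp}
\gamma_\Lambda(F\mid\tau')-\gamma_\Lambda(F\mid\tau)=\int_0^1\Cov_\Lambda^{(1-t)\tau+t\tau'}(F,W)\,dt .
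\end{equation}

We use two measures of the influence of the boundary. The first is
\[
m(r):=\sup_\tau|\gamma_{I_r}(\sigma_0\mid\tau)|,\qquad\text{with partial sums}\qquad M(r):=\sum_{x\in I_r}m(|x|).
\]
Here $m(0)=1$, and $m$ is non-increasing by consistency of the kernels. Weak limit points of $\gamma_{I_r}(\cdot\mid\tau^r)$ as $r\to\infty$ are Gibbs measures, so
\begin{equation}\label{eq:minf}
\lim_{r\to\infty}m(r)=\sup\{|\mu(\sigma_0)|:\ \mu\text{ a Gibbs measure}\}.
\end{equation}
The second allows the origin to be close to a fixed boundary:
\[
u(r):=\sup\big|\gamma_{\Lambda\cap I_r}(\sigma_0\mid\tau)-\gamma_{\Lambda\cap I_r}(\sigma_0\mid\tau')\big| .
\]
The supremum is over all intervals $\Lambda\ni0$ and all $\tau,\tau'$ that agree on $I_r\setminus\Lambda$. Thus $u\le u(0)=2$.

\begin{lem}\label{lem:tele}
Let $\Lambda\ni z$ be an interval and $F$ a bounded function of the spins in $\Lambda$. Then
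\[
|\Cov_\Lambda^\tau(F,\sigma_z)|\le\sum_{x\in\Lambda}u(|x-z|)\,\delta_xF .
\]
If $\Lambda=z+I_R$, then $u$ may be replaced by $2m$.
\end{lem}

\begin{proof}
List the sites $x_1,x_2,\dots$ of $\Lambda$ by increasing distance from $z$. Let $F_j$ be $F$ with the spins at $x_1,\dots,x_j$ replaced by a fixed element of $E$. Up to a constant, $F=\sum_j(F_{j-1}-F_j)$. The $j$-th term is bounded by $\delta_{x_j}F$ and does not depend on the spins in $\Lambda\cap(z+I_d)$, where $d=|x_j-z|$. In its covariance with $\sigma_z$ we may therefore replace $\sigma_z$ by its conditional expectation given the remaining spins. This conditional expectation takes values in a set of diameter at most $u(d)$, and at most $2m(d)$ if $z+I_d\subset\Lambda$.
\end{proof}

Apply the last assertion with $F=W$ in \eqref{eq:interp}. If $\tau,\tau'$ differ outside $I_R$ only on $Y$, we obtain
\begin{equation}\label{eq:far}
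|\gamma_{I_R}(\sigma_0\mid\tau)-\gamma_{I_R}(\sigma_0\mid\tau')|\le8\beta M(R)\max_{z\in I_R}\sum_{y\in Y}|y-z|^{-2}.
\end{equation}

\begin{lem}\label{lem:two}
Let $R\ge1$, let $|x-y|\ge3R$, and let $\Lambda$ contain $x+I_R$ and $y+I_R$. For all $a,a'\in\B$ and all $\tau$,
\[
\big|\gamma_\Lambda\big((a\cdot\sigma_x)(a'\cdot\sigma_y)\mid\tau\big)\big|\le m(R)^2+\frac{144\,\beta M(R)^2}{|x-y|^2}.
\]
\end{lem}

\begin{proof}
We may replace $a\cdot\sigma_x$ by $f:=\gamma_{x+I_R}(a\cdot\sigma_x\mid\cdot)$, which satisfies $|f|\le m(R)$. The two boxes are at distance at least $|x-y|/3$. So \eqref{eq:far} gives $\delta_vf\le72\beta M(R)|x-y|^{-2}$ for $v\in y+I_R$. Now condition on the spins outside $y+I_R$. The product of the conditional expectations of $f$ and $a'\cdot\sigma_y$ is at most $m(R)^2$ in modulus. Their conditional covariance is at most $2M(R)\max_v\delta_vf$ by Lemma \ref{lem:tele}.
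\end{proof}

Define
\[
\kappa(\ell):=\sup\ \gamma_I\Big(\Big|\sum_{x\in I}a_x\cdot\sigma_x\Big|\ \Big|\ \tau\Big),
\]
where the supremum is over intervals $I$ of length at most $\ell$, vectors $a_x\in\B$ and boundary conditions $\tau$. In the second moment of the sum, Lemma \ref{lem:two} applies to all but at most $10R\ell$ pairs. Since $M(R)\le2R$, for every $R\ge1$
\begin{equation}\label{eq:kappa}
\kappa(\ell)\le m(R)\,\ell+C(\beta,R)\sqrt\ell .
\end{equation}

\subsection{Intermediate measures}

\begin{prop}\label{prop:u}
Suppose that $\beta m(R)\le1/2000$ for some $R\ge1$. Then $u(r)\le A(1+r)^{-1/2}$ for all $r\ge0$, with $A$ depending only on $\beta$ and $R$.
\end{prop}

\begin{proof}
Put $\varepsilon:=1/(1000\beta)$. By \eqref{eq:kappa} there is an integer $\ell_0=\ell_0(\beta,R)$ such that $\kappa(\ell)\le\varepsilon\ell$ for $\ell\ge\ell_0$. Hence $\kappa(\ell)\le\varepsilon\ell+\ell_0$ for all $\ell$. Let $r$ be large, and take $\Lambda,\tau,\tau'$ as in the definition of $u(r)$. Let $\mu_0$ and $\mu_0'$ be the corresponding laws of the spins in $\Lambda\cap I_r$. The fields in \eqref{eq:field} satisfy $|b_x|\le8\beta/(r-|x|)$.

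\smallskip\noindent\underline{\emph{Shells.}}
Let $s$ be the largest integer with $2^s\ell_0\le r$. Define radii by $r_0:=r$,
\[
r_k:=r-2^{k-1}\ell_0\quad(1\le k\le s),\qquad r_k:=\lfloor r_{k-1}/2\rfloor\quad(k>s),
\]
stopping when $r_p=0$. Note that $r/4<r-r_s\le r/2$. The shell $S_k:=\{x\in\Lambda:r_k\le|x|<r_{k-1}\}$ consists of at most two intervals, each of length at most $r_{k-1}-r_k$. Put
\[
W_k:=\sum_{x\in S_k}b_x\cdot\sigma_x,\qquad\psi_k:=\min(1,e^{W_k}),\qquad\psi_k':=\min(1,e^{-W_k}).
\]
The \emph{intermediate measures} are the probability measures $\mu_k\propto\psi_1\cdots\psi_k\,\mu_0$ and $\mu'_k\propto\psi'_1\cdots\psi'_k\,\mu'_0$. Since $\mu_0'\propto e^{W_1+\dots+W_p}\mu_0$ and $e^{W_k}\psi_k'=\psi_k$, we have $\mu_p=\mu_p'$.

We claim that $\mu_{k-1}(\psi_k)\ge1-q_k$ and $\mu'_{k-1}(\psi'_k)\ge1-q_k$, where
\[
q_1:=1-e^{-16\beta\ell_0},\qquad q_k:=q:=16\beta\varepsilon\ \ (2\le k\le s),\qquad q_k:=\frac{64\beta}r(\varepsilon r_{k-1}+\ell_0)\ \ (k>s).
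\]
For $k=1$ this follows from $|W_1|\le16\beta\ell_0$. For $k\ge2$ we use $1-\psi_k\le|W_k|$. The density of $\mu_{k-1}$ with respect to $\mu_0$ does not involve $S_k$. So under $\mu_{k-1}$ each interval $I$ of $S_k$ has conditional law $\gamma_I$, and
\[
\mu_{k-1}(|W_k|)\le2\,\kappa(r_{k-1}-r_k)\max_{x\in S_k}|b_x| .
\]
If $k\le s$, then $r_{k-1}-r_k=2^{k-2}\ell_0$ and $|b_x|\le8\beta/(2^{k-2}\ell_0)$ on $S_k$. If $k>s$, then $|b_x|\le32\beta/r$ on $S_k$. This proves the claim, the primed case being identical. All $q_k$ lie in $(0,1)$ when $r$ is large.

\smallskip\noindent\underline{\emph{A renewal inequality.}}
As $\psi_k\le1$, the claim gives $(1-q_k)\mu_k\le\mu_{k-1}$. Hence
\[
\mu_{k-1}=(1-q_k)\mu_k+q_k\zeta_k
\]
for a probability measure $\zeta_k$. The density of $\zeta_k$ with respect to $\mu_0$ involves only $S_1\cup\dots\cup S_k$. So $\zeta_k$ has conditional law $\gamma_{\Lambda\cap I_{r_k}}$ on $\Lambda\cap I_{r_k}$. The same holds with primes, and therefore $|\zeta_k(\sigma_0)-\zeta_k'(\sigma_0)|\le u(r_k)$. Since $\mu_p=\mu_p'$, we conclude that
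\begin{equation}\label{eq:renewal}
u(r)\le\sum_{k=1}^p\pi_k\,u(r_k),\qquad\pi_k:=q_k\prod_{i<k}(1-q_i).
\end{equation}

\smallskip\noindent\underline{\emph{Induction on $r$.}}
Put $f_k:=\big((1+r)/(1+r_k)\big)^{1/2}$. It suffices to show that $\sum_k\pi_kf_k\le1$ for all $r\ge r_*$, where $r_*$ depends only on $\beta$ and $\ell_0$. Indeed, \eqref{eq:renewal} then proves the proposition by induction, with $A=2(1+r_*)^{1/2}$.

Let $\Pi:=(1-q_1)(1-q)^{s-1}$, so that $\sum_{k\le s}\pi_k=1-\Pi$. For $k\le s$ we have $f_k-1\le(r-r_k)/r\le2^{k-1-s}$. For $2\le k\le s$ we have $\pi_k=q\Pi(1-q)^{k-1-s}$. Hence
\[
\sum_{k\le s}\pi_k(f_k-1)\le2^{-s}+q\Pi\sum_{i\ge1}(2-2q)^{-i}\le(2q+o(1))\,\Pi\qquad(r\to\infty).
\]
For $k>s$ we have $\pi_k\le\Pi q_k$ and $f_k\le2(r/r_{k-1})^{1/2}$. These radii decrease geometrically, so $\sum_{k>s}r_{k-1}^{1/2}\le4\sqrt r$ and $\sum_{k>s}r_{k-1}^{-1/2}\le4$. Thus
\[
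\sum_{k>s}\pi_kf_k\le512\big(\beta\varepsilon+\beta\ell_0r^{-1/2}\big)\Pi .
\]
Altogether $\sum_k\pi_kf_k\le1-\Pi+(544\beta\varepsilon+o(1))\Pi$, which is at most $1$ for large $r$.
\end{proof}

\section{Concentration inequalities for the finite-volume Gibbs measures}\label{sec:conc}

\begin{prop}\label{prop:fin}
Suppose that $u(r)\le A(1+r)^{-1/2}$ for all $r$. There are constants $C$ and $D$, depending only on $\beta$ and $A$, with the following property. For every interval $\Lambda$ and every $\tau$, the measure $\gamma_\Lambda(\cdot\mid\tau)$ satisfies \eqref{eq:gcb} and \eqref{eq:cov} for all bounded measurable functions of the spins in $\Lambda$. Moreover, if $F$ is such a function and $\tau,\tau'$ differ outside $\Lambda$ only on $Y\subset\Lambda^c$, then
\begin{equation}\label{eq:bdry}
|\gamma_\Lambda(F\mid\tau)-\gamma_\Lambda(F\mid\tau')|\le C\sum_{x\in\Lambda}\frac{\delta_xF}{\dist(x,Y)} .
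\end{equation}
\end{prop}

\begin{proof}
Write $\langle\cdot\rangle$ for expectation under $\gamma_\Lambda(\cdot\mid\tau)$. Let $B\subset\Lambda$ be an interval. For $y\in B$ we have $\delta_y(\gamma_BF)=0$. For $y\in\Lambda\setminus B$, \eqref{eq:interp} and Lemma \ref{lem:tele} give
\begin{equation}\label{eq:block}
\delta_y(\gamma_BF)\le\delta_yF+2\beta\sum_{x,z\in B}|y-z|^{-2}u(|x-z|)\,\delta_xF .
\end{equation}
For an integer $L\ge2$ define a function $a\ge0$ on $\Z$ by
\[
a(y-x):=\frac{2\beta}L\sum_{i:\ x\in[i,i+L)\not\ni y}\ \ \sum_{z\in[i,i+L)}|y-z|^{-2}u(|x-z|).
\]
Then
\[
\|a\|_1=\frac{2\beta}L\sum_{x,z\in[0,L)}u(|x-z|)\sum_{y\notin[0,L)}|y-z|^{-2}=O(\beta AL^{-1/2}\log L).
\]
Fix $L$ so large that $\|a\|_1\le\frac12$. Clearly $a(k)\le C(1+|k|)^{-2}$. In a sum of $j$ integers equal to $k$, some term has modulus at least $|k|/j$. Hence the convolution powers satisfy $a^{*j}(k)\le Cj^32^{-j}(1+|k|)^{-2}$ for $j\ge1$. It follows that
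\[
\Gamma:=\mathbf 1_{I_L}*\sum_{j\ge0}a^{*j}\qquad\text{satisfies}\qquad\Gamma(k)\le C(1+|k|)^{-2}.
\]

Consider the non-empty blocks $B_i:=[i,i+L)\cap\Lambda$, and let $N$ be their number. Every site of $\Lambda$ lies in exactly $L$ of them. By \eqref{eq:block}, the operator $\mathcal T:=N^{-1}\sum_i\gamma_{B_i}$ satisfies
\[
\delta(\mathcal TF)\le\Big(1-\frac LN\Big)\delta F+\frac LN\,a*\delta F .
\]
For the semigroup $P_t:=\exp\big(\frac{tN}L(\mathcal T-1)\big)$ this gives
\[
\delta(P_tF)\le e^{-t}\sum_{j\ge0}\frac{t^j}{j!}\,a^{*j}*\delta F .
\]
In particular $P_tF\to\langle F\rangle$ uniformly, and $\int_0^\infty\delta(P_tF)\,dt\le\sum_ja^{*j}*\delta F$. Differentiating $\langle G\,P_tF\rangle$ and integrating over $t$, we find
\begin{equation}\label{eq:rep}
\Cov_\Lambda^\tau(F,G)=\frac1L\sum_i\int_0^\infty\big\langle\Cov_{B_i}(P_tF,G)\big\rangle\,dt ,
\end{equation}
where $\Cov_B$ is the conditional covariance given the spins outside $B$.

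Writing $\Cov_B$ in terms of two conditionally independent copies gives
\[
|\Cov_B(f,G)|\le\frac12\sum_{x,y\in B}\delta_xf\,\delta_yG .
\]
Two sites share at most $L$ blocks, and none if their distance is at least $L$. So \eqref{eq:rep} yields $|\Cov_\Lambda^\tau(F,G)|\le\frac12\sum_{x,y}\Gamma(y-x)\delta_xF\delta_yG$, which proves \eqref{eq:cov}.

Next take $G=e^{sF}$ with $s\ge0$. Since $|e^v-e^w|\le\frac12|v-w|(e^v+e^w)$, the same two copies give
\[
|\Cov_B(f,e^{sF})|\le\frac s2\,\gamma_B(e^{sF})\sum_{x,y\in B}\delta_xf\,\delta_yF .
\]
By \eqref{eq:rep} and Young's inequality,
\[
\frac d{ds}\log\big\langle e^{s(F-\langle F\rangle)}\big\rangle=\frac{\Cov_\Lambda^\tau(F,e^{sF})}{\langle e^{sF}\rangle}\le\frac s2\|\Gamma\|_1\|\delta F\|_2^2 .
\]
Integrating over $s\in[0,1]$ proves \eqref{eq:gcb}.

Finally, \eqref{eq:field}, \eqref{eq:interp} and \eqref{eq:cov} bound the left-hand side of \eqref{eq:bdry} by
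\[
C\sum_x\delta_xF\sum_{y\in Y}\sum_{z\in\Lambda}(1+|x-z|)^{-2}|y-z|^{-2}\le C\sum_x\delta_xF\sum_{y\in Y}|x-y|^{-2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem A}\label{sec:proof}

\subsection{The first part}\label{sec:first}
Let $v$ be the magnetisation at the origin of some Gibbs measure, and pass to the centred spins $\tilde\omega_x:=(\omega_x-v)/2\in\B$. Expand the energy in these variables. The quadratic term has the same couplings and inverse temperature $4\beta$. The linear term is $2\beta\,\tilde\omega_x\cdot\sum_{k\ne0}J_{0k}v$ at every site $x$, and we absorb it into the single-spin measure. This gives a \emph{centred model} of the form \eqref{eq:int}. Its kernels with boundary condition $(\tau-v)/2$ are the images of the original kernels with boundary condition $\tau$.

By \eqref{eq:minf}, its function $\tilde m$ satisfies $4\beta\lim_r\tilde m(r)\le2\beta\Delta(\beta)<1/2000$. So Propositions \ref{prop:u} and \ref{prop:fin} apply to the centred model. The conclusions of Proposition \ref{prop:fin} are unaffected by the change of variables, so they hold for the original model.

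Let $F$ be local. By \eqref{eq:bdry}, the oscillation of $\gamma_{I_r}(F\mid\tau)$ in $\tau$ tends to $0$ as $r\to\infty$. Hence the Gibbs measure $\mu$ is unique, and it is the limit of the finite-volume measures. The same argument, applied to $\gamma_{[0,N)}(\cdot\mid\tau)$ with $\tau=0$ at negative sites, gives $\nu$. The bounds \eqref{eq:gcb} and \eqref{eq:cov} pass to the limit for local functions. They extend to continuous functions, because freezing the spins outside a large interval gives a uniform approximation and does not increase any $\delta_xF$.

\subsection{The second part}
We work in the centred model, for which $m(r)\to0$ by uniqueness and \eqref{eq:minf}, and we drop the tildes. Changing the inverse temperature of the original model by $z$ adds to the exponent the terms
\begin{equation}\label{eq:pert}
z\,(v+2\sigma_x)\cdot J_{xy}(v+2\sigma_y),\qquad x<y .
\end{equation}
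We expand around the model in which $J(k)$ is replaced by $0$ for $k>\ell$. Its quantities carry a superscript $\ell$. Constants in this subsection do not depend on $\ell$.

\smallskip\noindent\underline{\emph{The truncated model.}}
For each $R$ we have $m^\ell(R)\to m(R)$ as $\ell\to\infty$. So for large $\ell$, Propositions \ref{prop:u} and \ref{prop:fin} apply with constants independent of $\ell$. Also $\kappa^\ell(\ell)/\ell\to0$ by \eqref{eq:kappa}.

Let $\mu^\ell$ be the unique Gibbs measure, and let $s_i$ be the configuration on $V_i:=[i\ell,(i+1)\ell)$. Only adjacent blocks interact. By \eqref{eq:bdry}, the law of $(s_i)_{i\ge1}$ given $(s_i)_{i\le0}$ is the limit of the kernels $\gamma^\ell_{[\ell,N)}$ as $N\to\infty$, and this limit depends only on $s_0$. So $(s_i)$ is a stationary Markov chain, with kernel $T$ say.

Apply \eqref{eq:bdry} to indicator functions of $s_k$. This shows that $T^k(s,\cdot)$ and $T^k(s',\cdot)$ are within $C/(k-1)$ in total variation, for all $s,s'$ and $k\ge2$. By submultiplicativity of this contraction coefficient, $T^k(s,\cdot)$ is within $C\vartheta^k$ of the stationary law, with $\vartheta<1$ independent of $\ell$.

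\smallskip\noindent\underline{\emph{The remaining terms.}}
For $i\ne j$ put
\[
d_{ij}:=|i-j|^2\sum_{y\in V_j}\Big|\sum_{x\in V_i,\ |x-y|>\ell}J_{yx}\sigma_x\Big|,\qquad d_i:=\sum_{j\ne i}\frac{d_{ij}}{|i-j|^2}.
\]
The matrices in this sum have norm at most $4(\ell|i-j|)^{-2}$. Hence $d_{ij}\le4$ and $d_i\le16$. Treating each coordinate separately, we also see that the conditional expectation of $d_i$ given the other blocks is at most $16n\kappa^\ell(\ell)/\ell$. Note that $d_i$ is a fixed function of $s_i$.

We have $d_{ij}\le\min(4,|i-j|^2d_i)\le4|i-j|^{1/2}d_i^{1/4}$. So the bonds of length greater than $\ell$ between $V_i$ and $V_j$ contribute to the exponent at most
\[
\beta|i-j|^{-2}\min(d_{ij},d_{ji})\le4\beta|i-j|^{-3/2}(d_id_j)^{1/8}
\]
in modulus. For $i<j$, let $W_{ij}$ be this contribution plus the terms \eqref{eq:pert} between $V_i$ and $V_j$. Include the terms \eqref{eq:pert} inside $V_i$ in $W_{i,i+1}$. For complex $z$ with $|z|<\ell^{-2}$, the terms \eqref{eq:pert} contribute at most $C\ell^{-1}|i-j|^{-2}$. Hence
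\[
|W_{ij}|\le C|i-j|^{-3/2}\varepsilon(s_i)\varepsilon(s_j),\qquad\varepsilon(s_i):=\max\big((d_i/16)^{1/8},\ell^{-1/2}\big)\le1 .
\]
By Jensen's inequality, $\sup T\varepsilon\to0$ as $\ell\to\infty$.

Fix $\ell$ so large that Lemma A.2 applies. Then
\[
\Xi_N(z):=\mu^\ell\Big(\exp\sum_{1\le i<j\le N}W_{ij}\Big)
\]
is analytic and has no zeros in the disc $|z|<\ell^{-2}$. Moreover $|\Xi_N(z)|\le e^{CN}$ and $\Xi_N(0)\ge e^{-CN}$. So the functions $(N\ell)^{-1}\log(\Xi_N(z)/\Xi_N(0))$ form a normal family. Boundary terms change the energy of $N$ blocks by $O(\log N)$. So for real $z$ these functions converge to the increment of the original pressure when its inverse temperature is changed by $z$. Vitali's theorem completes the proof.

\subsection{The third part}
Here $\Delta(\beta)=0$, so the first part applies, and $\mu(\sigma_x)=0$ for all $x$. Comparing $\tau$ with a boundary condition sampled from $\mu$ in \eqref{eq:bdry} gives
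\begin{equation}\label{eq:mag}
|\gamma_\Lambda(\sigma_x\mid\tau)|\le C/\dist(x,\Lambda^c)
\end{equation}
for all intervals $\Lambda\ni x$ and all $\tau$.

Let $\Lambda_N:=[-N,-1]$, and extend $\eta\in X_+$ by $0$ to the negative sites. Then $\La^N1(\eta)=Z_{\Lambda_N}(\eta)$. The continuous function $h_N:=\La^N1/Z_{\Lambda_N}(0)$ satisfies
\[
\log h_N(\eta)=\int_0^1\sum_{x\in\Lambda_N}b_x(\eta)\cdot\gamma_{\Lambda_N}(\sigma_x\mid t\eta)\,dt,\qquad b_x(\eta):=\beta\sum_{y\ge0}J_{xy}\eta_y ,
\]
and $|b_x(\eta)|\le2\beta/|x|$. By \eqref{eq:bdry} and consistency, each term of the sum converges as $N\to\infty$, uniformly in $t$ and $\eta$. By \eqref{eq:mag}, the terms with $|x|>j_0$ add up to at most
\[
C\sum_{j_0<j\le N}\frac1j\Big(\frac1j+\frac1{N+1-j}\Big)\le\frac C{j_0}+\frac{C\log N}N .
\]
Hence $\log h_N$ converges uniformly, and $h:=\lim h_N$ is positive and continuous. As $\La h_N$ is a constant multiple of $h_{N+1}$, we get $\La h=\lambda h$ for some $\lambda>0$. Since $h$ is bounded above and below, $\lambda$ is the spectral radius.

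For local $f$ and large $N$, the ratio $\La^Nf/\La^N1$ is the expectation of $f$ in $[0,N)$ with boundary condition $0$ on the left. By \eqref{eq:bdry} it converges uniformly to $\nu(f)$. By approximation, the same holds for all $f\in C(X_+)$. Normalise $h$ by $\nu(h)=1$. Taking $f=h$ shows that $\lambda^{-N}\La^N1\to h$, and so $\lambda^{-N}\La^Nf\to\nu(f)h$ uniformly.

Applying this to $\La f$ gives $\La^*\nu=\lambda\nu$. Any eigenprobability $\nu'$ has eigenvalue $\lambda$, as one sees by integrating $h$. Hence $\nu'(f)=\nu(f)\nu'(h)$ for all $f$, and $\nu'=\nu$.

\subsection{The fourth part}
In this subsection constants depend only on $n$ unless stated otherwise. In the first two steps we may assume that $\beta\ge2$, since a smaller $\beta$ can be absorbed into $J$. Put $\bar m(r):=M(r)/(2r-1)$ for $r\ge1$. This function is non-increasing, and $m(r)\le\bar m(r)\le1$.

\smallskip\noindent\underline{\emph{Loss of magnetisation.}}
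Suppose that $\bar m(R)\le w\le1$. For a large constant $C_1$ set
\[
N:=\lceil C_1\beta^2\rceil,\qquad\ell:=\lceil C_1\beta w^2\rceil,\qquad R':=NR,\qquad L':=2^\ell R',\qquad L:=NL'.
\]
We apply Proposition A.1. By Lemma \ref{lem:two} we may take $c(k)=Cw^2$ for $3\beta R\le k\le L/4$. For all other $k$ we take $c(k)=1$. Then
\[
\mathcal E\le C\beta\Big(\frac{w^2}\ell+\frac{\beta R}{R'}+\frac{L'}L\Big)\le\frac C{C_1},\qquad\frac{\beta M(R)}{R'}\le\frac{2w}{C_1}.
\]
So $m(L)\le w/5$ if $C_1$ is large enough. Then $M(8L)\le2Lw+14Lw/5$, and hence $\bar m(8L)\le w/2$.

Starting from $R=1$ and $w=1$, we obtain radii $R_j$ with
\begin{equation}\label{eq:flow}
\bar m(R_j)\le2^{-j},\qquad\log R_j\le C\sum_{i<j}\big(\beta4^{-i}+\log\beta\big)\le C(\beta+j\log\beta).
\end{equation}
In particular $m(r)\to0$. So every Gibbs measure has zero magnetisation, and parts (i)--(iii) apply.

\smallskip\noindent\underline{\emph{Upper bound on $\chi$.}}
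Apply Proposition A.1 with $\ell=1$, $R'=s\ge2R$ and $L=3s$. For $x\in I_{2s}$ and $|y-x|=k$, condition on the spins outside $x+I_{\min(k,s)}$. This shows that we may take $c(k)=m(\min(k,s))$. Then $\mathcal E\le C\beta\bar m(s)\le C\beta\bar m(R)$, and
\[
m(3s)\le C\,m(R)\sqrt{\beta\bar m(R)}+C\beta M(R)/s .
\]
Let $K\ge2$ be an integer and suppose that $\beta\bar m(R)\le K^{-2}$. Since $m(R)\le M(R)/R$, it follows that
\[
m(r)\le C\beta M(R)/r\qquad(R\le r\le KR).
\]
Indeed, for $r<6R$ this is monotonicity, and for $r\ge6R$ we take $s=\lfloor r/3\rfloor$. Summing over $r$ gives $M(KR)\le C\beta(\log K)M(R)$. With $K:=\lceil C_2\beta^5\rceil$ and $C_2$ large, this yields $M(KR)\le K^{1/4}M(R)$.

By \eqref{eq:flow} with $j=O(\log\beta)$, there is $\xi\le e^{C\beta}$ such that $\beta\bar m(R)\le K^{-2}$ for all $R\ge\xi$. Iterating from $R=\xi$ gives $M(r)\le2\xi(Kr)^{1/4}$ for all $r\ge1$. For $k\ge3$, Lemma \ref{lem:two} with $R=\lfloor k/3\rfloor$ now gives
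\[
|\mu(\sigma_0\cdot\sigma_k)|\le C\beta M(k)^2k^{-2}\le C\beta\xi^2K^{1/2}k^{-3/2}.
\]
Hence $\chi(\beta)\le e^{C\beta}$.

\smallskip\noindent\underline{\emph{Lower bounds.}}
Let $J(k)=k^{-2}$. These couplings are reflection positive. The infrared bound \cite{FILS} states the following. On a ring of even length with periodised couplings, the Fourier transform of the two-point function at a frequency $p$ with $0<|p|\le\pi$ is at most
\[
\frac n{2\beta\sum_{k\ge1}k^{-2}(1-\cos pk)}=\frac n{\beta(\pi|p|-p^2/2)}\le\frac{2n}{\pi\beta|p|}.
\]
By uniqueness the ring measures converge to $\mu$, so their spectral measures converge weakly. The bound therefore holds for the continuous function $\widehat G(p):=\sum_k\mu(\sigma_0\cdot\sigma_k)e^{ipk}$. Also $\widehat G\le\chi$ and $\chi\ge1$. Splitting the integral at $p=1/\chi$, we get
\[
\pi=\int_0^\pi\widehat G(p)\,dp\le1+\frac{2n}{\pi\beta}\log(\pi\chi).
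\]
As $\pi(\pi-1)/2>3$, this gives $\chi\ge\pi^{-1}e^{3\beta/n}$.

The bound $\mu(\sigma_0\cdot\sigma_k)\le C(\beta)k^{-2}$ follows from \eqref{eq:cov}. For the reverse bound, work in finite volume with $\tau=0$, and condition on everything except the signs of the first components $\omega_x^1$. These signs form an Ising ferromagnet. By Griffiths' inequalities \cite{Griffiths}, the correlation of the signs at $0$ and $k$ is at least $\tanh(\beta k^{-2}|\omega_0^1\omega_k^1|)$. The conditional density of one spin given the others is bounded below. So $|\omega_0^1|,|\omega_k^1|\ge\frac12$ with probability at least $c(\beta)>0$. The same applies to each component, and the lower bound follows. This completes the proof of Theorem A.

\section*{Appendix: a Mermin--Wagner estimate and a cluster expansion}

The first estimate keeps the actual two-point function in the cost of a spin wave. This is what makes the sum in \eqref{eq:flow} geometric.

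\begin{propAone}
Consider the $O(n)$ chain with $n\ge2$. Let $R,R',\ell,L$ be positive integers with $R'\ge2R$ and $L\ge L':=2^\ell R'$. Suppose that
\[
|\gamma_{I_L}(Q\sigma_x\cdot Q\sigma_y\mid\tau)|\le c(|x-y|)
\]
for all $x\in I_{L'}$, all $y\ne x$, all $\tau$ and all orthogonal projections $Q$ of rank two. Then, with an absolute constant $C$,
\[
m(L)\le m(R)\sqrt{\mathcal E}+\frac{64\beta M(R)}{R'},\qquad\mathcal E:=\frac{C\beta}{\ell^2}\sum_{k\ge1}\frac{c(k)}k\min\Big(1,\frac k{R'},\frac{L'}k\Big).
\]
\end{propAone}

\begin{proof}
Let $g(t):=\min(1,(2-|t|)_+)$ and
\[
\theta_x:=\frac\pi\ell\sum_{j=0}^{\ell-1}g\Big(\frac x{2^jR'}\Big).
\]
Then $\theta=\pi$ on $I_{R'}$ and $\theta=0$ outside $I_{L'}$. For positive integers $s$ and $k$, the differences $g((x+k)/s)-g(x/s)$ are bounded by $\min(1,k/s)$ and vanish for all but at most $8s$ values of $x$. Their squared $\ell^2$ norm is thus at most $8k\min(k/s,s/k)$. The triangle inequality and summation of two geometric series give
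\begin{equation}\label{eq:profile}
\sum_x(\theta_{x+k}-\theta_x)^2\le\frac{Ck}{\ell^2}\min\Big(1,\frac k{R'},\frac{L'}k\Big).
\end{equation}

Fix $\tau$, a unit vector $e$, and a plane containing $e$, with projection $Q$. Let $O_\pm$ rotate each $\omega_x$ in this plane by the angle $\pm\theta_x$. Write $\mu_0:=\gamma_{I_L}(\cdot\mid\tau)\propto e^{-H}\rho^{\otimes I_L}$, and let $\mu_\pm$ be the image of $\mu_0$ under $O_\pm^{-1}$. Since $\rho$ is rotation invariant, the relative entropy of $\mu_0$ with respect to $\mu_\pm$ equals $\mu_0(H\circ O_\pm-H)$. Both entropies are non-negative. Their sum is
\[
2\beta\sum_{x<y}J(y-x)\big(1-\cos(\theta_x-\theta_y)\big)\,\mu_0(Q\sigma_x\cdot Q\sigma_y),
\]
which is at most $\mathcal E$ by \eqref{eq:profile}. By Pinsker's inequality, $|\mu_0(f)-\mu_+(f)|\le2\sqrt{\mathcal E}\,\|f\|_\infty$ for every bounded $f$.

Take $f(\omega):=\gamma_{I_R}(e\cdot\sigma_0\mid\omega\mathbf 1_{I_{R'}})$, so that $|f|\le m(R)$. On $I_{R'}$ the map $O_+$ is a rigid rotation sending $e$ to $-e$. Hence $\mu_+(f)=-\mu_0(f)$, and $|\mu_0(f)|\le m(R)\sqrt{\mathcal E}$. By \eqref{eq:far}, $f$ differs from $\gamma_{I_R}(e\cdot\sigma_0\mid\omega)$ by at most $64\beta M(R)/R'$. The latter function has $\mu_0$-expectation $\mu_0(e\cdot\sigma_0)$. Taking the supremum over $e$ and $\tau$ proves the claim.
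\end{proof}

\begin{lemAtwo}
Let $C_0\ge1$ and $0<\vartheta<1$. There is $\eta=\eta(C_0,\vartheta)>0$ with the following property. Let $(s_i)$ be a stationary Markov chain with kernel $T$ and marginal $\mathsf p$, such that $\|T^k(s,\cdot)-\mathsf p\|\le C_0\vartheta^k$ in total variation norm for all $s$ and $k\ge1$. Let $W_{ij}(s_i,s_j)$ be complex functions with
\[
|W_{ij}|\le C_0|i-j|^{-3/2}\varepsilon(s_i)\varepsilon(s_j),\qquad0\le\varepsilon\le1,\qquad\sup T\varepsilon\le\eta .
\]
Then $\mathbb E\exp\sum_{1\le i<j\le N}W_{ij}\ne0$ for every $N$.
\end{lemAtwo}

\begin{proof}
Constants depend only on $C_0$ and $\vartheta$. Write $e^{W_{ij}}=1+f_{ij}$ and expand the product. This gives a sum over graphs without isolated vertices. The joint law of the variables at the vertices of such a graph is $\mathsf p$ times a product of kernels $T^k$, one for each pair of consecutive vertices. Write each of them as $\mathsf p+(T^k-\mathsf p)$ and expand again. Call a pair of consecutive vertices a \emph{link} if it carries the second term.

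Each resulting term factorises over the components connected by edges and links, which we call polymers. The support of a polymer consists of its vertices and the sites lying between linked vertices. The terms correspond bijectively to families of polymers with disjoint supports.

Consider a polymer with $p$ vertices. We have $|f_{ij}|\le C|i-j|^{-3/2}\varepsilon(s_i)\varepsilon(s_j)$, so every vertex receives at least one factor $\varepsilon$. Integrate the variables from right to left. The right end of a link of length $k$ contributes at most $\min(2\eta,C_0\vartheta^k)\le C\sqrt\eta\,\vartheta^{k/2}$. Every other vertex contributes at most $\mathsf p(\varepsilon)\le\eta$. So the weight $w$ of the polymer satisfies
\[
|w|\le(C\sqrt\eta)^p\prod_{\text{edges }ij}C|i-j|^{-3/2}\prod_{\text{links }ij}\vartheta^{|i-j|/2}.
\]

Choose $a>0$ with $e^{2a}\vartheta^{1/2}<1$. Give edges the weights $C|i-j|^{-3/2}$ and links the weights $(e^{2a}\vartheta^{1/2})^{|i-j|}$. These have a finite sum $V$ over $j$. Summing first over a spanning tree and then over the other bonds, the total weight of the connected structures with $p$ vertices, one of them prescribed, is at most $e^pV^{p-1}e^{Vp}$.

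The support of a polymer has size at most $p+\sum_{\text{links}}|i-j|$. If it contains a given site, then the nearest vertex at or to the left of that site is at some distance $d\ge0$. When $d>0$, that vertex starts a link of length greater than $d$. Hence, summing over the polymers whose support contains a given site,
\[
\sum|w|\,e^{a|\text{support}|}\le\sum_{d\ge0}e^{-ad}\sum_{p\ge2}(C\sqrt\eta)^p\le a
\]
if $\eta$ is small. This is the Koteck\'y--Preiss condition \cite{KP}, under which the partition function of a hard-core polymer gas does not vanish.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACCN} M. Aizenman, J. T. Chayes, L. Chayes, C. M. Newman, \emph{Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and Potts models}, J. Stat. Phys. 50 (1988), 1--40.

\bibitem{ADS} M. Aizenman, H. Duminil-Copin, V. Sidoravicius, \emph{Random currents and continuity of Ising model's spontaneous magnetization}, Comm. Math. Phys. 334 (2015), 719--742.

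\bibitem{AH} M. Aizenman, R. Holley, \emph{Rapid convergence to equilibrium of stochastic Ising models in the Dobrushin Shlosman regime}, in: Percolation Theory and Ergodic Theory of Infinite Particle Systems, Springer, 1987.

\bibitem{AN} M. Aizenman, C. M. Newman, \emph{Discontinuity of the percolation density in one dimensional $1/|x-y|^2$ percolation models}, Comm. Math. Phys. 107 (1986), 611--647.

\bibitem{AS} M. Aizenman, B. Simon, \emph{Local Ward identities and the decay of correlations in ferromagnets}, Comm. Math. Phys. 77 (1980), 137--143.

\bibitem{BD} R. Bauerschmidt, B. Dagallier, \emph{Log-Sobolev inequality for near critical Ising models}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{Berbee} H. Berbee, \emph{Uniqueness of Gibbs measures and absorption probabilities}, Ann. Probab. 17 (1989), 1416--1431.

\bibitem{Bh} D. Bhattacharya, \emph{Universal critical jump for inverse-square Ising ferromagnets}, arXiv:2610.36131.

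\bibitem{CO} M. Cassandro, E. Olivieri, \emph{Renormalization group and analyticity in one dimension: a proof of Dobrushin's theorem}, Comm. Math. Phys. 80 (1981), 255--269.

\bibitem{Chatterjee} S. Chatterjee, \emph{Stein's method for concentration inequalities}, Probab. Theory Related Fields 138 (2007), 305--321.

\bibitem{CGT1} J.-R. Chazottes, S. Gallo, D. Y. Takahashi, \emph{Optimal Gaussian concentration bounds for stochastic chains of unbounded memory}, arXiv:2001.06633.

\bibitem{CGT2} J.-R. Chazottes, S. Gallo, D. Y. Takahashi, \emph{Finitary coding and Gaussian concentration for random fields}, arXiv:2602.14618.

\bibitem{DS} R. L. Dobrushin, S. B. Shlosman, \emph{Constructive criterion for the uniqueness of Gibbs field}, in: Statistical Physics and Dynamical Systems, Birkh\"auser, 1985.

\bibitem{DGT} H. Duminil-Copin, C. Garban, V. Tassion, \emph{Long-range models in 1D revisited}, arXiv:2011.04642.

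\bibitem{DCT} H. Duminil-Copin, V. Tassion, \emph{A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model}, Comm. Math. Phys. 343 (2016), 725--745.

\bibitem{Dyson} F. J. Dyson, \emph{Existence of a phase-transition in a one-dimensional Ising ferromagnet}, Comm. Math. Phys. 12 (1969), 91--107.

\bibitem{EFMV} A. C. D. van Enter, R. Fern\'andez, M. Makhmudov, E. Verbitskiy, \emph{On an extension of a theorem by Ruelle to long-range potentials}, preprint, 2024.

\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb, B. Simon, \emph{Phase transitions and reflection positivity. I}, Comm. Math. Phys. 62 (1978), 1--34.

\bibitem{FP} J. Fr\"ohlich, C.-E. Pfister, \emph{On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems}, Comm. Math. Phys. 81 (1981), 277--298.

\bibitem{FS} J. Fr\"ohlich, T. Spencer, \emph{The phase transition in the one-dimensional Ising model with $1/r^2$ interaction energy}, Comm. Math. Phys. 84 (1982), 87--101.

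\bibitem{Griffiths} R. B. Griffiths, \emph{Correlations in Ising ferromagnets. I}, J. Math. Phys. 8 (1967), 478--483.

\bibitem{JOP} A. Johansson, A. \"Oberg, M. Pollicott, \emph{Continuous eigenfunctions of the transfer operator for Dyson models}, Math. Z. (2025).

\bibitem{Kos} J. M. Kosterlitz, \emph{Phase transitions in long-range ferromagnetic chains}, Phys. Rev. Lett. 37 (1976), 1577--1580.

\bibitem{KP} R. Koteck\'y, D. Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. 103 (1986), 491--498.

\bibitem{Kulske} C. K\"ulske, \emph{Concentration inequalities for functions of Gibbs fields with application to diffraction and random Gibbs measures}, Comm. Math. Phys. 239 (2003), 29--51.

\bibitem{M1} M. Makhmudov, \emph{Concentration inequalities and Transfer operators for supercritical Dyson models}, arXiv preprint, August 2025.

\bibitem{M2} M. Makhmudov, \emph{The eigenfunctions of the transfer operator for the Dyson model in a field}, preprint, 2025.

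\bibitem{MS} O. A. McBryan, T. Spencer, \emph{On the decay of correlations in $SO(n)$-symmetric ferromagnets}, Comm. Math. Phys. 53 (1977), 299--302.

\bibitem{MMR} A. Messager, S. Miracle-Sol\'e, J. Ruiz, \emph{Upper bounds on the decay of correlations in $SO(N)$-symmetric spin systems with long range interactions}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 40 (1984), 85--96.

\bibitem{Pfister} C.-E. Pfister, \emph{On the symmetry of the Gibbs states in two dimensional lattice systems}, Comm. Math. Phys. 79 (1981), 181--188.

\bibitem{Ruelle} D. Ruelle, \emph{Statistical mechanics of a one-dimensional lattice gas}, Comm. Math. Phys. 9 (1968), 267--278.

\bibitem{SZ} H. Spohn, W. Zwerger, \emph{Decay of the two-point function in one-dimensional $O(N)$ spin models with long-range interactions}, J. Stat. Phys. 94 (1999), 1037--1043.

\bibitem{Thouless} D. J. Thouless, \emph{Long-range order in one-dimensional Ising systems}, Phys. Rev. 187 (1969), 732--733.

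\end{thebibliography}

\end{document}
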